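\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\ox}{\otimes}
\newcommand{\x}{\times}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vf}{\varphi}
\newcommand{\us}{\underline{s}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{propo}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem*{conj}{The Level Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{exam}[lemma]{Example}

\title[Levels of quaternion algebras]{Almost no integer is the level of a quaternion algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the 1980s Lewis showed that the numbers $2^k$ and $2^k+1$ are levels of quaternion division algebras, and it was later conjectured that every positive integer is such a level. We disprove this conjecture. The levels and sublevels of quaternion algebras form a set of density zero, and the smallest missing number is $7$. We also show that $3\cdot 2^k$ is always a level and a sublevel, that $5$ is a sublevel, and that gaps occur for algebras of any fixed dimension.
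\end{abstract}
\maketitle

\section{Introduction}

The level of a ring is the least number of squares needed to write $-1$ as a sum of squares. Pfister \cite{Pfi} proved in 1965 that the level of a field, if finite, is a power of two. For commutative rings there is no restriction at all, as Dai, Lam and Peng \cite{DLP} deduced from the Borsuk--Ulam theorem.

Quaternion algebras are the first noncommutative case. Lewis \cite{Le1,Le2} realized the numbers $2^k$ and $2^k+1$ as levels of quaternion division algebras and asked which other values occur; see also \cite{Lee}. Laghribi and Mammone \cite{LM} obtained examples by means of function fields of quadrics. This method provides, for each $n$, a generic algebra $Q(n)$ in which $-1$ is a sum of $n$ squares. Hoffmann \cite{Ho2} bounded the level of $Q(n)$ from below and concluded that infinitely many levels are not of Lewis's form, although his bounds do not identify any of them. The expected answer, recorded as a conjecture in \cite{OS1}, has been that \emph{$Q(n)$ has level $n$, so that every positive integer is the level of a quaternion algebra}. To the best of our knowledge no integer had been excluded, and the first undecided cases were the levels $6$ and $7$ and the sublevel $5$.

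We show that the conjecture fails for almost all $n$, because Pfister's theorem has an analogue for quaternion algebras:
\begin{quote}
\emph{In the binary expansion of the level of a quaternion algebra, two adjacent digits $1$ are never followed, in any later place, by a third.}
\end{quote}
In particular $7$ is not a level. On the other hand $6$ is one, as is every number $3\cdot2^k$. We do not obtain the complete list of levels: below $18$ the values $10$ and $11$ remain undecided.

Our starting point is the counterexample of Klep and Unger \cite{KU} to the Procesi--Schacher conjecture. It rests on the observation that, by Springer's theorem, the form $\la1\ra\perp n\x\la -X,-Y,-XY\ra$ is anisotropic for every $n$, although it is indefinite at every ordering. The algebra $Q(n)$ is defined over the function field of this very form. Following Hoffmann, we turn such anisotropy into a lower bound for the level by a theorem of Karpenko and Merkurjev. The new ingredient is an upper bound which meets this lower bound infinitely often.

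Section~\ref{sec:problem} introduces the algebras $Q(n)$ and collects the results that we quote. The restriction on levels is proved in Section~\ref{sec:gaps}, and new values are realized in Section~\ref{sec:positive}. Section~\ref{sec:other} treats algebras of higher dimension.

Our references for quadratic forms and their function fields are \cite{Lam} and \cite{EKM}.

\section{The Level Conjecture}\label{sec:problem}

All fields have characteristic different from $2$. An \emph{algebra} is a finite-dimensional unital algebra over a field $F$, not necessarily associative. We write $n\x\psi$ for the orthogonal sum of $n$ copies of a quadratic form $\psi$, and $D(\psi)$ for the set of nonzero values of $\psi$. The standard bilinear form on $F^N$ is denoted by $v\cdot w$, and $|v|^2:=v\cdot v$.

\begin{defi} Let $A$ be an algebra.
\begin{enumerate}[\rm (1)]
\item The \emph{level} $s(A)$ is the least $n\geq1$ such that $-1$ is a sum of $n$ squares in $A$.
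\item The \emph{sublevel} $\us(A)$ is the least $n\geq 1$ such that $x_0^2+\cdots+x_n^2=0$ for some $x_0,\ldots,x_n\in A$ which are not all zero.
\end{enumerate}
Either invariant is $\infty$ if no such $n$ exists.
\end{defi}

Clearly $\us(A)\leq s(A)\leq s(F)$. For quaternion division algebras Hoffmann \cite{Ho3} proved that $s\leq\us+1$. The numbers $2^k$ occur as their sublevels \cite{Le1}, and so does $3$ \cite{KW}. A split quaternion algebra has level and sublevel $1$.

Let $C$ be a quaternion or octonion algebra over $F$, of dimension $d\in\{4,8\}$. Then $C=F\oplus C_0$, where $C_0$ is the space of pure elements, and $T(p):=p^2$ is a nonsingular quadratic form on $C_0$. It is the negative of the restriction of the norm form. If $x_i=c_i+p_i$ with $c_i\in F$ and $p_i\in C_0$, then
\begin{equation}\label{eq:squares}
\sum_i x_i^2=\sum_i\bigl(c_i^2+T(p_i)\bigr)+2\sum_i c_ip_i,
\end{equation}
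where the first sum on the right is a scalar and the second is pure.

\begin{defi}\label{def:generic}
Fix a formally real field $F_0$. Let $Q$ be the quaternion algebra $(-X,-Y)$ over $F_0(X,Y)$, so that
\[T=\la -X,-Y,-XY\ra.\]
Let $O$ be the octonion algebra over $F_0(X,Y,Z)$ whose norm form is $\la1,X\ra\ox\la1,Y\ra\ox\la1,Z\ra$. If $C$ is one of these two algebras and $K$ is its ground field, put
\[\vf_n:=\la1\ra\perp n\x T\qquad\text{and}\qquad C(n):=C\ox_K K(\vf_n).\]
\end{defi}

The generic zero of $\vf_n$ expresses $-1$ as a sum of $n$ squares of pure elements of $C(n)$. Hence $s(C(n))\leq n$.

\begin{conj}
For every $n\geq1$ the algebra $Q(n)$ has level $n$. In particular, every positive integer is the level of a quaternion division algebra.
\end{conj}

We shall use the following properties of Pfister forms, see \cite[Chapter~X, \S1]{Lam}. Here $\gamma'$ is the pure subform of a Pfister form $\gamma$, so $\gamma\simeq\la1\ra\perp\gamma'$.

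\begin{enumerate}[\rm (P1)]
\item An isotropic Pfister form is hyperbolic. In particular, if $2^t\x\la1\ra$ is isotropic over $F$, then $s(F)\leq2^{t-1}$.
\item If $\pi$ is a Pfister form and $\lambda\in D(\pi)$, then $\lambda\pi\simeq\pi$.
\item If $\tau$ and $\gamma$ are Pfister forms and $e\in D(\tau\ox\gamma')$, then $\tau\ox\gamma\simeq\tau\ox\la1,e\ra\ox\rho$ for some Pfister form $\rho$.
\end{enumerate}
The form $\la1\ra$ counts as a Pfister form here.

Now let $\psi$ be an anisotropic form over $F$ with $\dim\psi\geq3$. If $\psi$ is indefinite at an ordering of $F$, then this ordering extends to $F(\psi)$, because the function field of $\psi$ over the real closure is rational. Let $i_1(\psi)$ be the Witt index of $\psi$ over $F(\psi)$, and put
\[\dim_{\rm es}\psi:=\dim\psi-i_1(\psi)-1.\]

\begin{theorem}[{\cite[Theorem~3.1]{KM}}]\label{thm:KM}
Let $B$ be a complete integral variety over $F$ whose closed points all have even degree. Suppose that $B$ has a point over $F(\psi)$. Then:
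\begin{enumerate}[\rm (i)]
\item $\dim B\geq\dim_{\rm es}\psi$;
\item if $\dim B=\dim_{\rm es}\psi$, then $\psi$ is isotropic over $F(B)$.
\end{enumerate}
\end{theorem}

\section{The Gaps}\label{sec:gaps}

As in Pfister's proof, we multiply a relation $\sum x_i^2=0$ by a sum of $2^t$ squares. The multiplier contains $2^t$ parameters, and we spend them on making some of the $x_i$ vanish. For this the new relation has to depend \emph{linearly} on the parameters. Lemma~\ref{lem:comp} shows that this can be arranged for algebras of dimension four.

Let $A$ be an algebra over $F$. For $x=(x_1,\ldots,x_N)\in A^N=F^N\ox A$ we put
\[\sigma(x):=x_1^2+\cdots+x_N^2,\qquad [x]:=Fx_1+\cdots+Fx_N\subseteq A.\]
Let $U_x$ be the smallest subspace of $F^N$ with $x\in U_x\ox A$. Note that $\dim U_x\leq\dim A$.

\begin{lemma}\label{lem:sim}
Let $x\in A^N$ and $\nu\in F$. Let $\mu:U_x\to F^N$ be an injective linear map with $|\mu(v)|^2=\nu|v|^2$ for all $v\in U_x$. Then $y:=(\mu\ox\id)(x)$ satisfies $\sigma(y)=\nu\sigma(x)$ and $[y]=[x]$.
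\end{lemma}

\begin{proof}
Write $x=\sum_jv_j\ox a_j$, where the $v_j$ form a basis of $U_x$ and $a_j\in A$. Then
\[\sigma(x)=\sum_{j,l}(v_j\cdot v_l)\,a_ja_l.\]
Since the $v_j$ are linearly independent, $[x]$ is the span of the $a_j$. The same two statements hold for $y$, with $\mu(v_j)$ in place of $v_j$. By polarization $\mu(v_j)\cdot\mu(v_l)=\nu\,v_j\cdot v_l$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:short}
Assume that $F$ is infinite and that $1\leq r<N$. Let $y\in A^N$ be nonzero, with
\[\sigma(y)=0,\qquad y_1=\cdots=y_{r-1}=0,\qquad y_r\in F.\]
Then $\us(A)\leq N-r$. If in addition $1\in[y]$, then $s(A)\leq N-r$.
\end{lemma}

\begin{proof}
The first assertion is clear. So is the second if $y_r\neq0$, for then we can divide by $y_r^2$.

Suppose that $y_r=0$ and write $1=\sum_{i>r}\lambda_iy_i$ with $\lambda_i\in F$. Put $\lambda=\sum_{i>r}\lambda_i^2$. Choose $\kappa\in F^\x$ with $\kappa^2+\lambda\neq0$, and let $\xi=-2/(\kappa^2+\lambda)$. Then
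\[\sum_{i>r}(y_i+\xi\lambda_i)^2=2\xi+\lambda\xi^2=-(\kappa\xi)^2.\]
Dividing by $(\kappa\xi)^2$ exhibits $-1$ as a sum of $N-r$ squares.
\end{proof}

The next lemma belongs to the theory of spaces of similarities, for which see \cite{Sha}. We include a proof.

\begin{lemma}\label{lem:comp}
Let $\pi$ be an anisotropic Pfister form on a space $V$ of dimension at least $4$. Let $U\subseteq V$ be a subspace with $\dim U\leq4$. Then there is a bilinear map $f:U\x V\to V$ such that
\[\pi\bigl(f(v,u)\bigr)=\pi(v)\,\pi(u)\qquad\text{for all }v\in U,\ u\in V.\]
\end{lemma}

\begin{proof}
We may enlarge $U$ and assume that $\dim U=4$. Write $\pi|_U\simeq\lambda\la1,a,b,c\ra$ with $\lambda,a,b,c\in F^\x$. By (P2) we have $\lambda\pi\simeq\pi$, so $\la1,a,b,c\ra$ is a subform of $\pi$.

We claim that $\pi\simeq\omega\ox\rho$ for Pfister forms $\omega$ and $\rho$ such that $\dim\omega\in\{4,8\}$ and $\la1,a,b,c\ra$ is a subform of $\omega$. Witt cancellation gives $a\in D(\pi')$, so $\pi\simeq\la1,a\ra\ox\gamma_1$ by (P3). Cancelling $\la1,a\ra$, we find $b\in D(\la1,a\ra\ox\gamma_1')$. A second application of (P3) yields
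\[\pi\simeq\tau\ox\gamma,\qquad\text{where }\tau=\la1,a,b,ab\ra.\]
Cancelling $\la1,a,b\ra$ now shows that $c$ is represented by $\la ab\ra\perp\tau\ox\gamma'$. Thus $c=ab\,z^2+e$ with $z\in F$ and $e\in D(\tau\ox\gamma')\cup\{0\}$. If $e=0$, take $\omega=\tau$. If $e\neq0$, take $\omega=\tau\ox\la1,e\ra$. This form is a factor of $\pi$ by (P3), and it contains $\la1,a,b\ra\perp\la ab,e\ra$, hence also $\la1,a,b,c\ra$. The claim is proved.

The form $\omega$ is the norm form of a quaternion or octonion algebra $E$. By the claim, $(V,\pi)$ is an orthogonal sum of scaled copies of $(E,\omega)$. Left multiplication in each copy defines a bilinear map $g:E\x V\to V$ with $\pi(g(w,u))=\omega(w)\pi(u)$. Choose a linear map $\iota:U\to E$ with $\pi(v)=\lambda\,\omega(\iota v)$, and a linear map $\theta:V\to V$ with $\pi(\theta u)=\lambda\pi(u)$. Then $f(v,u):=\theta\bigl(g(\iota v,u)\bigr)$ has the required property.
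\end{proof}

\begin{theorem}\label{thm:gap}
Let $A$ be a quaternion algebra over a field $F$. Let $k\geq0$ and let $N$ be a positive multiple of $2^{k+2}$.
\begin{enumerate}[\rm (i)]
\item If $s(A)<N$, then $s(A)\leq N-2^k$.
\item If $\us(A)<N$, then $\us(A)\leq N-2^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $r=2^k$ and $V=F^{4r}$, and let $\pi=4r\x\la1\ra$ be the standard form on $V$. If $\pi$ is isotropic, then (P1) gives
\[\us(A)\leq s(A)\leq s(F)\leq2r\leq N-r.\]
We may therefore assume that $\pi$ is anisotropic. In particular, $F$ is infinite.

In both cases the hypothesis provides a nonzero $x\in A^N$ with $\sigma(x)=0$. In case (i) we can take one entry of $x$ equal to $1$, so that $1\in[x]$.

Write $F^N=V\perp\cdots\perp V$ with $M=N/4r$ summands, and let $v^{(1)},\ldots,v^{(M)}$ be the components of a vector $v\in F^N$. The projection $U^{(b)}$ of $U_x$ to the $b$th summand has dimension at most $4$. Let $f_b:U^{(b)}\x V\to V$ be given by Lemma~\ref{lem:comp}. For $u\in V$ define
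\[\mu_u:U_x\to F^N,\qquad v\mapsto\bigl(f_1(v^{(1)},u),\ldots,f_M(v^{(M)},u)\bigr).\]
Then $|\mu_u(v)|^2=\pi(u)|v|^2$. If $u\neq0$ and $v^{(b)}\neq0$, then $f_b(v^{(b)},u)\neq0$, because $\pi$ is anisotropic. So $\mu_u$ is injective for $u\neq0$.

The tuple $y(u):=(\mu_u\ox\id)(x)\in A^N$ depends linearly on $u$. Consider the conditions
\[y(u)_1=\cdots=y(u)_{r-1}=0,\qquad y(u)_r\in F.\]
They amount to $4(r-1)+3=4r-1$ homogeneous linear equations for $u$. Since $\dim V=4r$, there is a solution $u\neq0$. By Lemma~\ref{lem:sim} we have $\sigma(y(u))=0$ and $[y(u)]=[x]$. Thus $y(u)\neq0$, and $1\in[y(u)]$ in case (i). Both assertions now follow from Lemma~\ref{lem:short}.
\end{proof}

\begin{exam}\label{ex:seven}
Take $k=1$ and $N=8$. The theorem says that \emph{if $-1$ is a sum of seven squares in a quaternion algebra, then it is a sum of six}. So the Level Conjecture fails for $n=7$. In this case Lemma~\ref{lem:comp} is just the eight-square identity, and the proof consists in solving seven linear equations in eight unknowns.
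\end{exam}

\begin{coro}\label{cor:binary}
Let $m<\infty$ be the level or the sublevel of a quaternion algebra. If the last digit $1$ in the binary expansion of $m$ is replaced by $0$, then no two adjacent digits $1$ remain. The number of such integers $m\leq x$ is $O(x^{0.695})$.
\end{coro}

\begin{proof}
Let $k\geq0$ and apply Theorem~\ref{thm:gap} to the least multiple $N$ of $2^{k+2}$ that exceeds $m$. We find that the remainder of $m$ modulo $2^{k+2}$ is at most $3\cdot2^k$. Hence, if the digits of $2^{k+1}$ and $2^k$ in $m$ are both $1$, then all lower digits vanish. This is the first assertion.

Let $\Phi_1=\Phi_2=1,\Phi_3=2,\ldots$ be the Fibonacci numbers. There are $\Phi_{j+2}$ binary strings of length $j$ without two adjacent digits $1$. Sorting the integers by the position of their last digit $1$, we see that exactly
\[\sum_{j=0}^{n-1}\Phi_{j+2}=\Phi_{n+3}-2\]
positive integers below $2^n$ satisfy our condition. The estimate follows, since $\log_2\frac{1+\sqrt5}{2}<0.695$.
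\end{proof}

The excluded numbers below $64$ are
\[7,\quad 13,14,15,\quad 23,\quad 25,\ldots,31,\quad 39,\quad 45,46,47,\quad 49,\ldots,63.\]

\section{New Values}\label{sec:positive}

In this section $C$ is one of the algebras $Q$ and $O$ of Definition~\ref{def:generic}, $K$ is its ground field and $d=\dim C$. We call an ordering of $K$ \emph{definite} if it makes all the variables positive. Such orderings exist, and $T$ is negative definite at each of them.

The following is the argument of \cite[Lemma~3.1]{KU}, with the entry $1$ repeated as well.

\begin{lemma}\label{lem:springer}
For every $N\geq1$ the form $N\x(\la1\ra\perp T)$ is anisotropic over every odd degree extension of $K$.
\end{lemma}

\begin{proof}
Up to sign, the entries of $\la1\ra\perp T$ are the $d$ squarefree monomials in the variables, each occurring once. Embed $K$ in the field of iterated Laurent series over $F_0$. There all the iterated residue forms of $N\x(\la1\ra\perp T)$ are equal to $\pm N\x\la1\ra$, and so are anisotropic over $F_0$. By Springer's theorem on complete discretely valued fields \cite[Chapter~VI, \S1]{Lam}, the form is anisotropic over $K$. By Springer's theorem on odd degree extensions \cite[Chapter~VII, \S2]{Lam}, it remains so over every such extension.
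\end{proof}

For $m\geq1$ we consider the projective $K$-schemes
\begin{align*}
V_m&\subseteq\PP(K\oplus C^m),&&\text{defined by }\ z^2+x_1^2+\cdots+x_m^2=0,\\
W_m&\subseteq\PP(C^{m+1}),&&\text{defined by }\ x_0^2+x_1^2+\cdots+x_m^2=0.
\end{align*}
By \eqref{eq:squares}, each is cut out by $d$ quadratic equations. If $L/K$ is a field extension, then $s(C\ox L)\leq m$ implies $V_m(L)\neq\emptyset$, and $\us(C\ox L)\leq m$ implies $W_m(L)\neq\emptyset$. We write $x_i=c_i+p_i$ as in \eqref{eq:squares} and let $c$ be the vector of all the $c_i$.

\begin{lemma}\label{lem:dim}
All closed points of $V_m$ and of $W_m$ have even degree. Moreover:
\begin{enumerate}[\rm (i)]
\item the parts of $V_m$ where $c\neq0$ and where $c=0$ have dimension at most $dm-d$ and $(d-1)m-1$, respectively;
\item the parts of $W_m$ where $c\neq0$ and where $c=0$ have dimension at most $dm-1$ and $(d-1)(m+1)-2$, respectively.
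\end{enumerate}
\end{lemma}

\begin{proof}
By the scalar part of \eqref{eq:squares}, a point of $V_m$ or $W_m$ is a nontrivial zero of $(m+1)\x(\la1\ra\perp T)$. So the first assertion follows from Lemma~\ref{lem:springer}.

The pure part of \eqref{eq:squares} vanishes if and only if the tuple $(p_i)$ lies in $c^\perp\ox C_0$. For $V_m$, the triples $(z,c,(p_i))$ with $c\neq0$ and $(p_i)\in c^\perp\ox C_0$ form a vector bundle over the space of nonzero vectors $c$. This is an irreducible variety of dimension $1+m+(d-1)(m-1)$, on which the scalar equation does not hold identically. Imposing that equation and projectivizing lowers the dimension by $2$, which leaves $dm-d$. The part with $c=0$ is the quadric of $\vf_m$, of dimension $(d-1)m-1$.

For $W_m$, the corresponding vector bundle has dimension $m+1+(d-1)m$, which leaves $dm-1$. The part with $c=0$ is the quadric of $(m+1)\x T$.
\end{proof}

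\begin{propo}\label{prop:lower}
Let $n\geq d-1$. Then $C(n)$ is a division algebra, and
\[s(C(n))\geq\frac{d-1}{d}\,(n+1),\qquad\us(C(n))\geq\frac{d-1}{d}\,n.\]
\end{propo}

\begin{proof}
The form $\vf_n$ is anisotropic by Lemma~\ref{lem:springer}. At a definite ordering it has one positive entry and $(d-1)n$ negative entries. This ordering therefore extends to $K(\vf_n)$. It follows that the norm form of $C(n)$ is anisotropic, so that $C(n)$ is a division algebra. It also follows that $i_1(\vf_n)=1$, so
\[\dim_{\rm es}\vf_n=(d-1)n-1.\]

Let $m=s(C(n))$. Then $V_m$ has a point over $K(\vf_n)$. We apply Theorem~\ref{thm:KM}(i) to the closure of the image of this point, with its reduced structure. By Lemma~\ref{lem:dim} we obtain
\[(d-1)n-1\leq\max\{dm-d,\ (d-1)m-1\}.\]
Hence $m\geq(d-1)(n+1)/d$ or $m\geq n$. The second inequality implies the first, because $n\geq d-1$.

For $m=\us(C(n))$, the same argument with $W_m$ gives
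\[(d-1)n-1\leq\max\{dm-1,\ (d-1)(m+1)-2\}.\]
Hence $m\geq(d-1)n/d$ or $m\geq n$, and the proposition follows.
\end{proof}

\begin{remark}
This is Hoffmann's method \cite{Ho2}, which O'Shea extended in \cite{OS1}. Hoffmann works with the quadric given by the scalar part of \eqref{eq:squares}. This yields $s(Q(n))\geq3n/4$, which suffices for the lower bound on the level in the next theorem. Retaining the pure part lowers the dimension by three, and we use this gain for the sublevels.
\end{remark}

\begin{theorem}\label{thm:values}
For every $k\geq0$, the quaternion division algebra $Q(2^{k+2}-1)$ has level and sublevel $3\cdot2^k$.
\end{theorem}

\begin{proof}
Let $n=2^{k+2}-1$. Since $s(Q(n))\leq n<2^{k+2}$, Theorem~\ref{thm:gap} gives
\[\us(Q(n))\leq s(Q(n))\leq2^{k+2}-2^k=3\cdot2^k.\]
By Proposition~\ref{prop:lower} we have $\us(Q(n))\geq3\cdot2^k-\frac34$.
\end{proof}

Thus Theorem~\ref{thm:gap} is sharp for $N=2^{k+2}$, and the constant $3/4$ in Hoffmann's bound cannot be improved. For $k=0$ we recover the sublevel $3$ of \cite{KW}.

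The sublevel $5$ requires a different function field, and the equality case of Theorem~\ref{thm:KM}.

\begin{theorem}\label{thm:five}
Let $K=F_0(X,Y)$ and $\psi=6\x\la -X,-Y,-XY\ra$. Then $Q\ox_KK(\psi)$ is a quaternion division algebra of sublevel $5$.
\end{theorem}

\begin{proof}
A nontrivial zero of $\psi$ consists of six pure quaternions whose squares add up to $0$. So the sublevel is at most $5$. It remains to show that $W_4$ has no point over $K(\psi)$; this also implies that the algebra is not split.

Suppose that there is such a point, and let $B\subseteq W_4$ be the reduced closure of its image. The form $\psi$ is anisotropic by Lemma~\ref{lem:springer}, and $\dim\psi=2^4+2$. An anisotropic form of dimension $2^t+j$ with $1\leq j\leq2^t$ has $i_1\leq j$, by \cite{Ho1}. Hence $\dim_{\rm es}\psi\geq15$. On the other hand $\dim B\leq15$ by Lemma~\ref{lem:dim}. By Theorem~\ref{thm:KM}, we must have $\dim B=15=\dim_{\rm es}\psi$, and $\psi$ is isotropic over $K(B)$.

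We now determine $K(B)$. The part of $W_4$ where $c=0$ has dimension at most $13$, so $c\neq0$ at the generic point of $B$. Consider the projection from $W_4\setminus\{c=0\}$ to $\PP^4$ given by $c$. Its fibre over the point with coordinate vector $c$ is the affine hypersurface
\[|c|^2+\sum_{i=0}^4T(p_i)=0\]
in the $12$-dimensional space $c^\perp\ox C_0$. This is indeed a hypersurface, since a hyperplane in a nonsingular $5$-dimensional quadratic space is not totally isotropic. All fibres thus have dimension $11$. It follows that $B$ dominates $\PP^4$ and that its generic fibre is the whole generic fibre of the projection, which is integral. Therefore $K(B)$ is the function field over $K(\PP^4)$ of the nonsingular form
\[\chi=\la|c|^2\ra\perp c^\perp\ox T.\]
Here $c$ is the generic point of $\PP^4$, and $c^\perp$ carries the restriction of the standard form.

A definite ordering of $K$ extends to the rational function field $K(\PP^4)$. There $|c|^2$ is positive and $c^\perp\ox T$ is negative definite. So $\chi$ is indefinite, and the ordering extends further to $K(B)$. But then $\psi$ is negative definite over $K(B)$, which contradicts its isotropy.
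\end{proof}

Combining the results above with the examples of Lewis, we obtain:

\begin{coro}\label{cor:small}\mbox{}
\begin{enumerate}[\rm (i)]
\item Let $1\leq m\leq17$ and $m\neq10,11$. Then $m$ is the level of a quaternion division algebra if and only if $m\notin\{7,13,14,15\}$.
\item Let $1\leq m\leq8$. Then $m$ is the sublevel of a quaternion division algebra if and only if $m\neq7$.
\end{enumerate}
\end{coro}

\begin{remark}\label{rem:more}
The numbers $2^k$, $2^k+1$ and $3\cdot2^k$ do not exhaust the levels. Indeed, Proposition~\ref{prop:lower} and Theorem~\ref{thm:gap} give
\[9\cdot2^k\leq s\bigl(Q(12\cdot2^k-1)\bigr)\leq11\cdot2^k,\]
and for $k\geq1$ this interval contains no number of these three types.
\end{remark}

\section{Algebras of Higher Dimension}\label{sec:other}

The proof of Lemma~\ref{lem:comp} depends on the bound $\dim U\leq4$. For larger algebras we can apply a composition formula to the coordinates that are to vanish, instead of to $U_x$. This produces shorter gaps.

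Let $\varrho$ be the Hurwitz--Radon function, so that $\varrho(2^{4a+b})=8a+2^b$ for $0\leq b\leq3$. By the Hurwitz--Radon theorem \cite{Sha}, for $r\leq\varrho(2^t)$ there are matrices $J_1,\ldots,J_r\in M_{2^t}(F)$ such that
\[J_iu\cdot J_lu=\delta_{il}\,|u|^2\qquad\text{for all }u\in F^{2^t}.\]

\begin{theorem}\label{thm:general}
Let $A$ be an algebra of dimension $d\geq2$ over $F$. Let $r\geq2$ and $t$ be integers with $r\leq\varrho(2^t)$ and $rd\leq2^t$, and let $N$ be a positive multiple of $2^t$. If $s(A)<N$, then $s(A)\leq N-r$. The same holds for $\us(A)$.
\end{theorem}

\begin{proof}
If $2^t\x\la1\ra$ is isotropic, then $s(F)\leq2^{t-1}\leq N-r$ and we are done. So assume that it is anisotropic. Then $F$ is infinite, as $2^t\geq4$. Choose a nonzero $x\in A^N$ with $\sigma(x)=0$, and with $1\in[x]$ in the case of the level.

For $v\in F^N$ write $v\cdot x\in A$ for the linear combination of the entries of $x$ with coefficient vector $v$. For $u\in F^{2^t}$ and $1\leq i\leq r$ put $v_i=(J_iu,0,\ldots,0)\in F^N$. The conditions
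\[v_1\cdot x=\cdots=v_{r-1}\cdot x=0,\qquad v_r\cdot x\in F\]
amount to $rd-1<2^t$ homogeneous linear equations for $u$. Fix a solution $u\neq0$ and let $\nu=|u|^2\neq0$.

The vectors $v_1,\ldots,v_r$ are pairwise orthogonal and satisfy $|v_i|^2=\nu$. By (P2) we have $N\x\la1\ra\simeq N\x\la\nu\ra$. By Witt cancellation, these vectors therefore extend to an orthogonal basis $v_1,\ldots,v_N$ of $F^N$ with $|v_i|^2=\nu$ for all $i$. The linear map $\mu(v)=(v_1\cdot v,\ldots,v_N\cdot v)$ is bijective and satisfies $|\mu(v)|^2=\nu|v|^2$. Now Lemmas~\ref{lem:sim} and~\ref{lem:short} apply to $y=(v_1\cdot x,\ldots,v_N\cdot x)$.
\end{proof}

Taking $r=2$ shows that the analogue of the Level Conjecture fails in every dimension.

\begin{coro}
Let $A$ be an algebra of dimension $d\geq2$ and let $2^t\geq2d$. Then neither the level nor the sublevel of $A$ is congruent to $-1$ modulo $2^t$. In particular, no octonion algebra has level or sublevel $15$.
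\end{coro}

O'Shea \cite{OS2} constructed octonion algebras of level $6$ and $7$. We can add four further values.

\begin{coro}
Each of the numbers $14$, $28$, $56$ and $112$ is the level and the sublevel of an octonion division algebra.
\end{coro}

\begin{proof}
Let $1\leq k\leq4$ and $n=2^{k+3}-1$. The values of $\varrho(2^{k+3})$ are $9$, $10$, $12$ and $16$, so $2^k\leq\varrho(2^{k+3})$. Theorem~\ref{thm:general} with $d=8$, $r=2^k$ and $N=2^t=2^{k+3}$ gives $s(O(n))\leq7\cdot2^k$. Proposition~\ref{prop:lower} gives $\us(O(n))\geq7\cdot2^k-\frac78$.
\end{proof}

One question remains open: is every integer that satisfies the condition of Corollary~\ref{cor:binary} the level of a quaternion algebra? The first cases to be decided are $10$ and $11$.

\end{document}
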